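\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Focusing IDNLS with square-summable data]{Long-time asymptotics for the focusing integrable discrete nonlinear Schr\"odinger equation: arbitrary square-summable data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove soliton resolution for the focusing Ablowitz--Ladik equation for every initial value in $\ell^2$, with no hypothesis on the scattering data. Uniformly on the lattice, the solution approaches a sum of reflectionless solutions, one for each eigenvalue velocity. In the $\ell^2$ norm, it resolves into solitons and radiation if and only if the scattering coefficient $a$ has no singular inner factor. This condition is generic, but it fails for some rapidly decreasing data. The proof combines compactness with the canonical factorization of bounded holomorphic functions.
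\end{abstract}

\section{Introduction}

We consider the focusing integrable discrete nonlinear Schr\"odinger equation (IDNLS) of Ablowitz and Ladik \cite{AL},
\begin{equation}\label{eq:AL}
i\frac{d}{dt}R_n+(R_{n+1}-2R_n+R_{n-1})+|R_n|^2(R_{n+1}+R_{n-1})=0,\qquad n\in\mathbb Z.
\end{equation}
Our only assumption is the finiteness of the conserved mass
\[
M=M(R)=\sum_n\log(1+|R_n|^2).
\]
The scattering coefficient $a(\lambda)$ is then a bounded holomorphic function on the unit disk $\D$. Our $\lambda$ is $z^{-2}$ in the notation of \cite{APT,Y}, so a quartet of eigenvalues becomes a single zero of $a$. For $\lambda=e^{-s+i\xi}$ put
\[
E=E(\lambda;n,t)=\lambda^ne^{it(\lambda+\lambda^{-1}-2)},\qquad
\tw(\lambda)=2\,\frac{\sinh s}{s}\,\sin\xi .
\]
On the unit circle $\T$, $\tw=2\sin\xi$ is the group velocity. We have
\begin{equation}\label{eq:modE}
\log|E|=s\,(t\tw(\lambda)-n).
\end{equation}
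The bright soliton with eigenvalue $\lambda\in\D$ and norming constant $\gamma\neq0$ is
\[
\mathrm{BS}(n,t;\lambda,\gamma)=(|\lambda|^{-1}-|\lambda|)\frac{\gamma E}{1+|\gamma E|^2},
\]
and its velocity is $\tw(\lambda)$.

In general $a$ is the product of a Blaschke product, an outer function and a singular inner function. The mass splits accordingly as $M=M_d+M_{ac}+M_s$. Informally, our result is
\[
R_n(t)\sim\sum_vQ^v_n(t)+t^{-1/2}\sum_{j=1}^2f_j(n/t,t)\,e^{itp_j(n/t)}.
\]
Here $v$ runs over the velocities of the eigenvalues, $Q^v$ is a reflectionless solution, and $|f_j|$ and $p_j$ are explicit. If the eigenvalues $\lambda_j$ are simple, their velocities are distinct and $M_s=0$, then the first sum is
\[
\sum_j\mathrm{BS}\Bigl(n,t;\lambda_j,\gamma_j\frac{a_{>v_j}(\lambda_j)}{a_{<v_j}(\lambda_j)}\Bigr),\qquad v_j=\tw(\lambda_j),
\]
where $a_{>v}$ and $a_{<v}$ collect the parts of $a$ that are faster and slower than $v$. The sum may be infinite. The approximation by $\sum Q^v$ is always valid in $\ell^\infty$. A resolution in $\ell^2$ holds exactly when $M_s=0$; the mass $M_s$ goes neither to solitons nor to radiation. The precise statements are Theorems \ref{thm:sup} and \ref{thm:l2}.

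Let us recall the earlier work. Yamane \cite{Y} treated rapidly decreasing data by the nonlinear steepest descent method of \cite{DZ}. He assumed that $a$ has no zero on $\T$ (no spectral singularity) and that the eigenvalues are simple and have distinct velocities. Chen, Fan and Wang \cite{CFW} allowed multiple eigenvalues and data with $\sum(1+n^2)|R_n|^2<\infty$. Theirs is the most general result known to us. It still excludes spectral singularities, and hence infinitely many eigenvalues. For the focusing NLS, generic data were treated in \cite{BJM} and the effect of a spectral singularity in \cite{K}, while Schwartz data with infinitely many eigenvalues go back to \cite{Z}. The rogue waves of infinite order \cite{BLM,BM2} decay anomalously slowly in time. Adriazola and Kevrekidis \cite{AK} constructed their lattice analogue, whose $a$ is a singular inner function. These solutions also decay slowly in space, unlike the example in our appendix. For related questions about other equations, see \cite{GG} on infinitely many Benjamin--Ono solitons and \cite{C} on generalized modified scattering for the defocusing NLS.

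Our results settle the soliton resolution conjecture for \eqref{eq:AL} in $\ell^2$: it is true in the supremum norm and false, in general, in the $\ell^2$ norm. We obtain no rates, so under their hypotheses \cite{Y,CFW} give finer pointwise information. Also, the phase of $f_j$ is read off from the solution itself, unless the data satisfy a mild decay condition.

We do not use steepest descent. The study of limit points of translates follows an idea of Remling \cite{R}, applied to the KdV flow by Kotani \cite{Ko}. The matrix $U$ below is the analogue of the fundamental solution in the robust inverse scattering transform \cite{BM1}. The differential equation in Section \ref{sec:rad} is that of the parabolic cylinder model \cite{I,DZ}, and the local averages used there resemble the wave packet testing of \cite{IT}.

Sections \ref{sec:ST} and \ref{sec:red} set up the scattering transform and construct $Q^v$. The theorems are stated in Section \ref{sec:main} and proved in Sections \ref{sec:rays}--\ref{sec:est}. The appendix discusses the condition $M_s=0$.

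\section{Scattering transform}\label{sec:ST}

Equation \eqref{eq:AL} is a locally Lipschitz ODE in $\ell^2$. The time derivative of $\log(1+|R_n|^2)$ is $2\im(\bar R_{n-1}R_n-\bar R_nR_{n+1})$, so $M$ is conserved. Since $\|R\|_2^2\le e^M-1$, solutions are global.

Vectors carry the Euclidean norm and matrices the operator norm. A scalar or $\mathbb C^2$-valued holomorphic function on $\D$ is \emph{Schur} if its modulus is at most $1$. A vector Schur function $\chi$ is \emph{primitive} if it has no zero and $\int_0^{2\pi}\log|\chi(re^{i\xi})|\,d\xi\to0$ as $r\to1$. In that case $|\chi|=1$ a.e.\ on $\T$, by Fatou's lemma. Moreover a scalar Schur function $g$ with $|\chi|\le|g|$ is a unimodular constant, by the mean value property of $\log|g|$. In particular, the components of $\chi$ have no common inner factor.

Put
\[
\rho_n=(1+|R_n|^2)^{-1/2},\quad K_n=\rho_n\begin{bmatrix}1&-\bar R_n\\R_n&1\end{bmatrix}\in SU(2),\quad T_n=\diag(1,\lambda)K_n .
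\]
The Ablowitz--Ladik scattering problem is equivalent to either of
\begin{equation}\label{eq:rec}
\phi_{n+1}=T_n\phi_n,\qquad \psi_n=K_n^{-1}\diag(\lambda,1)\psi_{n+1}.
\end{equation}
The next proposition is essentially the half-line theory of the $SU(2)$ nonlinear Fourier transform \cite{Ts,AMT}. We include a proof.

\begin{prop}\label{prop:jost}
\textup{(i)} For $R\in\ell^2$, the recursions \eqref{eq:rec} have unique Schur solutions with $\phi_n\to e_1$ as $n\to-\infty$ and $\psi_n\to e_2$ as $n\to\infty$. They are primitive. The matrix $\Phi_n=\Phi_n[R]=[\phi_n,\psi_n]$ satisfies
\begin{equation}\label{eq:zero}
\Phi_n(0)=\begin{bmatrix}1&\bar R_n\\0&1\end{bmatrix}\diag\Bigl(\prod_{l<n}\rho_l,\ \prod_{l\ge n}\rho_l\Bigr),
\end{equation}
and for all $N\ge1$,
\begin{equation}\label{eq:off}
|\phi_{n,2}|\le\sum_{l=1}^N|R_{n-l}||\lambda|^l+|\lambda|^N,\qquad
|\psi_{n,1}|\le\sum_{l=0}^{N-1}|R_{n+l}||\lambda|^l+|\lambda|^N.
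\end{equation}
\textup{(ii)} A Schur solution of the first recursion on $n\le0$, or of the second on $n\ge0$, is $g\phi_n$ or $g\psi_n$ respectively, with a scalar Schur function $g$.\\
\textup{(iii)} Let $\Theta$ have Schur columns, and let $\Theta(0)$ be upper triangular with positive diagonal. Then $\Theta=\Phi_0[Q]\diag(g_-,g_+)$ for some $Q\in\ell^2$ and Schur functions with $g_\pm(0)>0$.\\
\textup{(iv)} The map $R\mapsto\Phi_0[R]$ is continuous from $\ell^2$ to $H^2$.
\end{prop}

\begin{proof}
We treat $\psi$; the case of $\phi$ is symmetric. A Schur solution $\chi_n=(x_n,y_n)^T$ of the second recursion obeys
\[
x_n=\rho_n(\lambda x_{n+1}+\bar R_ny_{n+1}),\qquad y_n=\rho_n(y_{n+1}-\lambda R_nx_{n+1}).
\]
Iterating the first relation gives \eqref{eq:off} for $x_n$. The second then gives
\[
\sum_{l\ge n}|y_l-y_{l+1}|\le\frac{2}{1-|\lambda|}\sum_{l\ge n}|R_l|^2 .
\]
Hence $\chi_n\to ge_2$ for a Schur function $g$. For the truncations $R1_{n<N}$, with $\chi_n=e_2$ for $n\ge N$, these bounds are uniform in $N$, and Montel's theorem produces $\psi$. The norm of $\chi_n-g\psi_n$ is nondecreasing in $n$ and tends to $0$, so it vanishes. This proves uniqueness and (ii). Setting $\lambda=0$ gives \eqref{eq:zero}. Since $|\psi_n|\ge|\lambda|^N|\psi_{n+N}|$, the function $\psi_n$ has no zero, and
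\[
\frac1{2\pi}\int_0^{2\pi}\log|\psi_n(re^{i\xi})|\,d\xi\ge N\log r+\sum_{l\ge n+N}\log\rho_l .
\]
Letting $r\to1$ and then $N\to\infty$ shows that $\psi_n$ is primitive.

For (iii), start from the second column $\chi_0$ of $\Theta$. For $n\ge0$ define $\bar Q_n=x_n(0)/y_n(0)$ and $\chi_{n+1}=\diag(\lambda^{-1},1)K_n\chi_n$, where $K_n$ is built from $Q_n$. Then $\chi_{n+1}$ is Schur by the maximum principle, and $y_{n+1}(0)=y_n(0)/\rho_n$. Thus $\prod_{n\ge0}\rho_n\ge y_0(0)>0$, so $Q$ is square-summable and (ii) applies. For the first column use $Q_{n-1}=y_n'(0)/x_n(0)$ and $\chi_{n-1}=T_{n-1}^{-1}\chi_n$ for $n\le0$.

If $R^k\to R$ in $\ell^2$, every limit point of $\psi_0[R^k]$ is $g\psi_0[R]$ by (ii). By \eqref{eq:zero}, $g(0)=1$, so $g=1$. All the $H^2$ norms equal $1$, and (iv) follows.
\end{proof}

A scalar Schur function $f$ with $f(0)>0$ has the canonical factorization \cite[Ch.~II]{G}
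\[
f(\lambda)=\prod_j\frac{|\lambda_j|}{\lambda_j}\frac{\lambda_j-\lambda}{1-\bar\lambda_j\lambda}\cdot\exp\Bigl(-\frac12\int_\T\frac{\zeta+\lambda}{\zeta-\lambda}\,d\mu_f(\zeta)\Bigr).
\]
The positive measure $\mu_f$ on $\T$ is the weak limit of $\log|f(re^{i\xi})|^{-2}\,d\xi/2\pi$ as $r\to1$. We extend it to $\overline\D$ by adding $\sum_j\log|\lambda_j|^{-2}\delta_{\lambda_j}$. Then $\mu_{fg}=\mu_f+\mu_g$ and $\mu_f(\overline\D)=-2\log f(0)$.

The function $a=a[R]=\det\Phi_n$ is Schur and does not depend on $n$. Its zeros are the \emph{eigenvalues}. At a simple one, the \emph{norming constant} is defined by $\phi_0(\lambda_j)=\gamma_j\psi_0(\lambda_j)$. By \eqref{eq:zero}, $a(0)=e^{-M/2}$, so $\mu=\mu_a$ has total mass $M$. We split $\mu$ into its part in $\D$, its absolutely continuous part $\log|a|^{-2}d\xi/2\pi$ on $\T$, and its singular part on $\T$. Their masses are $M_d$, $M_{ac}$ and $M_s$.

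For a solution $R(t)$ write $\Phi(n,t)=[\phi,\psi]=\Phi_n[R(t)]$ and $\Phi^0=[\phi^0,\psi^0]=\Phi(0,0)$.

\begin{prop}\label{prop:time}
There is a matrix $U=U(\lambda;n,t)$, holomorphic in $\lambda\ne0$ and unitary on $\T$, such that $\det U=E$, $U(n+1,t)=T_nU(n,t)$ and
\begin{equation}\label{eq:U}
\Phi(n,t)=U\,\Phi^0\diag(1,E^{-1}).
\end{equation}
In particular, $a$ does not depend on $t$.
\end{prop}

\begin{proof}
Put $\omega=(\lambda+\lambda^{-1}-2)/2$, $\kappa_n=\re(R_{n-1}\bar R_n)$ and
\[
V_n=i\begin{bmatrix}-\omega-\kappa_n&\lambda^{-1}\bar R_n-\bar R_{n-1}\\ \lambda R_n-R_{n-1}&\omega+\kappa_n\end{bmatrix}.
\]
This matrix is traceless, and skew-Hermitian on $\T$. Equation \eqref{eq:AL} gives $\dot T_n=V_{n+1}T_n-T_nV_n$. Let $\dot Y_n=V_nY_n$ and $Y_n(0)=I$. For fixed $0<|\lambda|<1$, the vectors $e^{i\omega t}Y_n\phi_n[R(0)]$ and $e^{-i\omega t}Y_n\psi_n[R(0)]$ solve \eqref{eq:rec} at time $t$. They have the right limits, because $Y_n\to\diag(e^{-i\omega t},e^{i\omega t})$ as $|n|\to\infty$. By the monotonicity of norms used above, they equal $\phi_n[R(t)]$ and $\psi_n[R(t)]$. Set $U(0,t)=e^{i\omega t}Y_0(t)$ and extend in $n$ by the recursion.
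\end{proof}

Solving \eqref{eq:U} for $U$, we get
\begin{equation}\label{eq:aU}
aU=\phi\,(\psi^0_2,-\psi^0_1)-E\psi\,(\phi^0_2,-\phi^0_1).
\end{equation}
Therefore $|a|\|U\|\le1+|E|$ and
\begin{equation}\label{eq:key}
|\phi||\psi^0|\le|a|\|U\|+|E|,\qquad|\psi||\phi^0|\le|a|\|U/E\|+|1/E|.
\end{equation}

We call $R$ \emph{reflectionless} if $a$ is inner. A matrix with Schur columns and inner determinant is itself inner, that is, unitary a.e.\ on $\T$. This is the equality case of Hadamard's inequality.

\begin{lem}\label{lem:refl}
If $R$ is reflectionless, then $\|R\|_\infty\le\sinh(M/2)$. If $a$ is a single Blaschke factor with zero $\lambda_1$, then $R_n(t)=\mathrm{BS}(n,t;\lambda_1,\gamma_1)$.
\end{lem}

\begin{proof}
Let $H=\Phi_n(0)^*\Phi_n(0)$. By \eqref{eq:zero}, $\bar R_n=e^{M/2}H_{12}$. Since $0\le H\le I$ and $\det H=e^{-M}$, we have $|H_{12}|\le(1-e^{-M})/2$, which is the bound. In the second case let $\Pi_1$ be the orthogonal projection onto the kernel of $\Phi(n,t)$ at $\lambda_1$. By \eqref{eq:U}, this kernel is spanned by $(1,-\gamma_1E)^T$. The matrix $\Phi(n,t)(I-\Pi_1+a^{-1}\Pi_1)$ is inner with determinant $1$, hence constant. So $H=I-(1-|\lambda_1|^2)\Pi_1$, and the formula follows.
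\end{proof}

\begin{lem}\label{lem:small}
If $\|R\|_\infty\le\varepsilon<1$, then $a$ has no zero in $|\lambda|<r_\varepsilon:=\bigl(\frac{1-\varepsilon}{1+\varepsilon}\bigr)^2$.
\end{lem}

\begin{proof}
Let $k=r_\varepsilon^{-1/2}$ and $|\lambda|<k^{-2}$. By \eqref{eq:rec}, $|\phi_{n,2}|\le|\phi_{n,1}|$ implies $|\phi_{n+1,2}|\le k|\lambda||\phi_{n+1,1}|$. Likewise $|\lambda\psi_{n+1,1}|\le|\psi_{n+1,2}|$ implies $|\psi_{n,1}|\le k|\psi_{n,2}|$. By induction from $\mp\infty$, both conclusions hold for all $n$. Hence $|\phi_{n,2}\psi_{n,1}|<|\phi_{n,1}\psi_{n,2}|$.
\end{proof}

\section{Reduction to reflectionless solutions}\label{sec:red}

For $v\in[-\infty,\infty]$ let $a_{<v}$, $a_v$, $a_{>v}$ be the Schur functions, positive at $0$, whose measures are the restrictions of $\mu$ to $\{\tw<v\}$, $\{\tw=v\}$, $\{\tw>v\}$. Put $D_v=\diag(a_{<v},a_{>v})$. The set $\{\tw=v\}$ meets $\T$ in at most two points, so $a_v$ is inner. It has no inner factor in common with $a_{<v}a_{>v}$, and it equals $1$ for all but countably many $v$.

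\begin{prop}\label{prop:Q}
For each real $v$ there is a solution $Q^v$ of \eqref{eq:AL} in $\ell^2$ with $a[Q^v]=a_v$ such that, with $\Theta(n,t)=\Phi_n[Q^v(t)]$, the matrix
\[
Z(n,t)=\Phi(n,t)\,(\adj D_v)\,\Theta(n,t)^{-1}
\]
is holomorphic in $\D$ and bounded by $2$ for all $n$ and $t$. At a simple eigenvalue $\lambda_j$ of velocity $v$, the norming constant of $Q^v$ is $\gamma_j\,a_{>v}(\lambda_j)/a_{<v}(\lambda_j)$.
\end{prop}

\begin{proof}
Let $\Psi=\Phi^0\adj D_v=[a_{>v}\phi^0,a_{<v}\psi^0]$. In the Hardy space $H^2$ of row vectors, consider the closed shift-invariant subspace generated by the rows of $\Psi$ and of $a_vI$. By the Beurling--Lax theorem \cite{H}, it is $H^2\Theta$ for a $2\times2$ inner matrix $\Theta$, unique up to a constant unitary left factor. So $\Psi=Z\Theta$ with $Z$ holomorphic and $\|Z\|\le2$.

The determinant of any two generating rows is divisible by $a_v$, and hence so is $\det\Theta$. Conversely, $\det\Theta$ divides both $a_v^2$ and $\det\Psi=a_v(a_{<v}a_{>v})^2$, so it divides $a_v$. Choose the unitary factor so that $\Theta(0)$ is upper triangular with positive diagonal. Then $\det\Theta=a_v$.

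By Proposition \ref{prop:jost}(iii), $\Theta=\Phi_0[Q]\diag(g_-,g_+)$, where $g_\pm$ divide $a_v$. Now $g_-$ divides the first column $a_{>v}\phi^0$ of $Z\Theta$, so it divides the primitive vector $\phi^0$. Hence $g_-=1$, and likewise $g_+=1$. Let $Q^v$ be the solution with initial value $Q$, and let $\tilde U$ be its matrix from Proposition \ref{prop:time}. Then $Z(n,t)=UZ\tilde U^{-1}$. The left side is holomorphic near $0$. The right side is holomorphic for $\lambda\neq0$ and bounded near $\T$, with boundary values of norm at most $2$. The bound follows from the maximum principle. Finally, $\Theta(\lambda_j)$ and $\Psi(\lambda_j)$ have the same one-dimensional kernel, which gives the norming constant.
\end{proof}

Let $\mathcal V=\{v_1,v_2,\dots\}$ be the set of velocities of the eigenvalues. It may be empty, finite or infinite. Since $\sum_vM(Q^v)\le M$, Lemma \ref{lem:refl} gives
\begin{equation}\label{eq:tail}
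\sum_{v\in\mathcal V}\sup_{n,t}|Q^v_n(t)|<\infty .
\end{equation}

\section{Asymptotics in the half-plane $t>0$}\label{sec:main}

\begin{thm}\label{thm:sup}
Let $R(0)\in\ell^2$ be arbitrary.\\
\textup{(i)} \textbf{(soliton resolution)} As $t\to\infty$,
\[
\sup_{n\in\mathbb Z}\Bigl|R_n(t)-\sum_{v\in\mathcal V}Q^v_n(t)\Bigr|\to0 .
\]
\textup{(ii)} \textbf{(profiles)} Suppose that $t_k\to\infty$, $n_k/t_k\to v\in[-\infty,\infty]$ and $R_{n_k+n}(t_k)\to P_n$ for each $n$. Then $a[P]$ is a Blaschke product with simple zeros, and these are eigenvalues of $R$ of velocity $v$.\\
\textup{(iii)} \textbf{(mass distribution)} The measures $\sum_n\log(1+|R_n(t)|^2)\,\delta_{n/t}$ converge weakly to the image of $\mu$ under $\tw$.
\end{thm}

\begin{proof}
See Section \ref{sec:rays}.
\end{proof}

\begin{rem}
If $a_v$ is a single Blaschke factor, then $Q^v$ is the shifted 1-soliton displayed in the introduction, by Lemma \ref{lem:refl} and Proposition \ref{prop:Q}. If distinct eigenvalues have distinct velocities, then every nonzero profile in (ii) is a 1-soliton, whatever the multiplicities and the singular factor. By (i) and Lemma \ref{lem:small}, $\|R(t)\|_\infty\to0$ if and only if there is no eigenvalue.
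\end{rem}

Next we describe the radiation. For $|v|<2$ put $\xi_1=\arcsin(v/2)$, $\xi_2=\pi-\xi_1$ and
\[
p_j(v)=v\xi_j+2\cos\xi_j-2,\quad
\nu_j(v)=\frac{\log|a(e^{i\xi_j})|^{-2}}{4\pi|\cos\xi_j|},\quad
\beta_j(v)=2\nu_j\cos\xi_j .
\]
Extend these functions by $0$ to $|v|\ge2$. Note that $\int(\nu_1+\nu_2)\,dv=M_{ac}$. Given measurable functions with $|f_j(v,t)|^2=\nu_j(v)$, set
\begin{equation}\label{eq:W}
W_n(t)=t^{-1/2}\sum_{j=1}^2e^{itp_j(n/t)}\cdot\frac{\sqrt t}{2}\int_{|v-n/t|<t^{-1/2}}f_j(v,t)\,dv .
\end{equation}
The local average replaces the value $f_j(n/t,t)$, since $\nu_j$ is merely integrable.

To state a converse, we use two very weak notions. A family $X(t)\in\ell^2$ is \emph{concentrated} if for each $\eta>0$ there is $L$ such that, for large $t$, $X(t)$ is within $\eta$ in $\ell^2$ of a sequence with at most $L$ nonzero terms. It is \emph{dispersed} if the same holds with a sequence bounded by $Lt^{-1/2}$. Finite sums of solitons with fixed eigenvalues and arbitrary positions and phases are concentrated. Solutions of the linear equation in $\ell^2$ are dispersed, by density and stationary phase, and so is \eqref{eq:W}.

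\begin{thm}\label{thm:l2}
Let $R(0)\in\ell^2$ be arbitrary.\\
\textup{(i)} The phases of $f_1,f_2$ can be chosen so that
\begin{equation}\label{eq:defect}
\lim_{\varepsilon\to0}\limsup_{t\to\infty}\sum_{n:\,|R_n(t)|\le\varepsilon}|R_n(t)-W_n(t)|^2=M_s .
\end{equation}
If $M_s=0$, then
\begin{equation}\label{eq:res}
\lim_{J\to\infty}\limsup_{t\to\infty}\Bigl\|R(t)-\sum_{i\le J}Q^{v_i}(t)-W(t)\Bigr\|_2=0 .
\end{equation}
\textup{(ii)} If $\sum|n|^\alpha|R_n(0)|<\infty$ for some $\alpha>0$, then \textup{(i)} holds with $f_j(v,t)=C_j(v)e^{i\beta_j(v)\log t}$, where $C_j$ does not depend on $t$.\\
\textup{(iii)} If $X$ is concentrated and $X'$ is dispersed, then
\[
\liminf_{t\to\infty}\|R(t)-X(t)-X'(t)\|_2^2\ge M_s .
\]
\end{thm}

\begin{proof}
See Section \ref{sec:est}, which relies on Section \ref{sec:rad}.
\end{proof}

\begin{rem}
The data in \cite{Y,CFW} satisfy $M_s=0$ and the condition in (ii). So do all exponentially decaying data, with or without spectral singularities. See Proposition \ref{prop:generic}.
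\end{rem}

\section{Limits along rays}\label{sec:rays}

The following estimate rests on the unitarity of $U$ on $\T$.

\begin{lem}\label{lem:bdry}
Let $\zeta\in\T$, $0<\delta\le1$ and $L\ge1$. Suppose that $|E(\zeta e^{iw})|\le L$ on the half-disk $\{|w|<\delta,\ \im w>0\}$. Then, with an absolute constant $C$,
\[
\log\|U(\zeta e^{iw})\|\le C\,\frac{\im w}{\delta}\,\log\frac{2L}{|a(\zeta e^{-s})|}
\]
for $|w|\le\delta/2$, $\im w\ge0$ and any $s\in[\delta/4,\delta/2]$. The same holds with $U/E$ and $1/E$ in place of $U$ and $E$.
\end{lem}

\begin{proof}
The function $\log^+\|U\|$ is subharmonic, continuous on the closed half-disk and zero on the diameter. Let $H$ be the harmonic function with the same boundary values. By \eqref{eq:aU}, $\log^+\|U\|$ is at most the superharmonic function $\log(2L/|a|)$, and therefore so is $H$. By odd reflection, $H$ is an integral over the semicircle against a kernel comparable to $\delta^{-1}\im w\,\sin\vartheta$ for $|w|\le\delta/2$. Hence $H(w)\le C\delta^{-1}\im w\,H(is)$.
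\end{proof}

Let $t_k\to\infty$ and $n_k/t_k\to v\in[-\infty,\infty]$. Passing to a subsequence, we may assume for each $n$ that $R_{n_k+n}(t_k)\to P_n$ and that $\Phi(n_k+n,t_k)$ converges locally uniformly in $\D$. Then $P\in\ell^2$. By Proposition \ref{prop:jost}(ii),
\begin{equation}\label{eq:lim}
\Phi(n_k,t_k)\to\Phi_0[P]\diag(g_-,g_+),\qquad a=g_-g_+a[P],
\end{equation}
where $g_\pm$ are Schur, and $g_\pm(0)>0$ by \eqref{eq:zero}. A subscript $k$ will mean evaluation at $(n_k,t_k)$.

\begin{prop}\label{prop:split}
We have $g_-=a_{<v}h_-$ and $g_+=a_{>v}h_+$, where $h_\pm$ are inner and $h_-h_+a[P]=a_v$. In particular, $\Phi(n_k,t_k)\to D_v$ if $a_v=1$.
\end{prop}

\begin{proof}
We show that $\mu_{g_-}\ge\mu$ on $\{\tw<v\}$. Near any point of this set, \eqref{eq:modE} shows that $|E_k|\le1$ for large $k$ and that $E_k\to0$ inside $\D$.

Let $\zeta\in\T$ with $\tw(\zeta)<v$. Lemma \ref{lem:bdry} gives $\|U_k\|\le|\lambda|^{-C}$ near $\zeta$, with $C$ independent of $k$. Passing to the limit in \eqref{eq:key}, we get
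\begin{equation}\label{eq:div}
|g_-|\,|\phi_0[P]|\,|\psi^0|\le|a|\,|\lambda|^{-C}\quad\text{near }\zeta .
\end{equation}
Take logarithms on $|\lambda|=r$, integrate against a nonnegative continuous function supported near $\zeta$, and let $r\to1$. The two primitive factors contribute nothing. Hence $\mu_{g_-}\ge\mu$ on an arc around $\zeta$.

Let $\lambda_j$ be an eigenvalue with $\tw(\lambda_j)<v$. On a small circle around it, $\|U_k\|\le2/|a|$ is bounded uniformly in $k$, and the same bound holds inside. So \eqref{eq:div} holds near $\lambda_j$ as well, and $g_-$ vanishes there at least to the order of $a$.

The second inequality in \eqref{eq:key} gives $\mu_{g_+}\ge\mu$ on $\{\tw>v\}$ in the same way. The claim now follows from $\mu=\mu_{g_-}+\mu_{g_+}+\mu_{a[P]}$. If $a_v=1$, then $h_\pm=1$ and $M(P)=0$.
\end{proof}

\begin{prop}\label{prop:profile}
The function $a[P]$ is a Blaschke product with simple zeros.
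\end{prop}

\begin{proof}
We may assume that $v$ is finite. Fix a row vector $\eta$ and a column vector $x$. With $\phi,\psi$ taken at $(n_k,t_k)$, put
\[
X_k=(\eta\phi)\det(x,\psi^0),\qquad Y_k=(\eta\psi)\det(x,\phi^0),\qquad u_k=\eta U_kx .
\]
By \eqref{eq:aU}, $X_k-E_kY_k=au_k$. Differentiating in $\lambda$, we obtain
\begin{equation}\label{eq:G}
t_kG_k:=X_k'Y_k-X_kY_k'-\frac{E_k'}{E_k}X_kY_k=(au_k)'Y_k-au_k\Bigl(Y_k'+\frac{E_k'}{E_k}Y_k\Bigr).
\end{equation}
The functions $X_k,Y_k$ are uniformly bounded, and $E_k'/(t_kE_k)\to\lambda^{-2}\pi(\lambda)$, where $\pi(\lambda)=i(\lambda^2-1)+v\lambda$. Hence $|G_k|\le C/(1-|\lambda|)$ for $|\lambda|\ge1/2$, and
\[
G_k\to G=-\lambda^{-2}\pi\,g_-g_+\cdot(\eta\phi_0[P])(\eta\psi_0[P])\det(x,\psi^0)\det(x,\phi^0)
\]
locally uniformly in $\D\setminus\{0\}$.

Let $\lambda_0=e^{-s+i\xi}$ be a zero of $a_v$ of order $l$. By \eqref{eq:G}, $G_k$ vanishes there to order at least $l-1$, and so does $G$. Choose $\eta,x$ so that the last four factors of $G$ are nonzero at $\lambda_0$. We have
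\[
\pi(\lambda_0)/\lambda_0=v-2\cosh s\sin\xi-2i\sinh s\cos\xi .
\]
This is nonzero, because $v=2s^{-1}\sinh s\sin\xi$ and $\sinh s<s\cosh s$. Thus $g_-g_+$ vanishes to order at least $l-1$, and $a[P]$ to order at most $1$.

Now let $\zeta\in\T$ be an atom of $\mu$ of mass $\sigma$, and let $\Sigma=\exp\bigl(-\frac\sigma2\frac{\zeta+\lambda}{\zeta-\lambda}\bigr)$. On the disk $\Omega=\{|\lambda-3\zeta/4|<1/4\}$ we have $1-|\lambda|\ge|\lambda-\zeta|^2$. Since $a/\Sigma$ is Schur, it follows that $|a|+|a'|\le C|\Sigma||\lambda-\zeta|^{-2}$ on $\Omega$. So, by the last expression in \eqref{eq:G}, the function $(\lambda-\zeta)^2G_k/\Sigma$ is bounded on $\Omega$ for each fixed $k$. On $\partial\Omega\setminus\{\zeta\}$, where $|\Sigma|$ is constant, it is bounded uniformly in $k$. By the Phragm\'en--Lindel\"of principle, the uniform bound holds in $\Omega$. Outside $\Omega$, $|\Sigma|$ is bounded below. Hence $\Sigma$ divides the bounded function $\lambda^2(\lambda-\zeta)^2G$.

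The components of a primitive vector have no common inner factor. So we can choose $\eta,x$ so that each of the last four factors of $G$ is not identically zero and has no singular atom at $\zeta$. Then $\Sigma$ divides $g_-g_+$, and $\mu_{a[P]}(\{\zeta\})=0$. By Proposition \ref{prop:split}, $\mu_{a[P]}$ is carried by $\{\tw=v\}$, which contains at most two points of $\T$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sup}]
Part (ii) follows from the last two propositions. By \eqref{eq:zero},
\[
\sum_{l<n}\log(1+|R_l|^2)=-2\log\phi_{n,1}(0).
\]
If $a_v=1$ and $n/t\to v$, this tends to $-2\log a_{<v}(0)=\mu(\{\tw<v\})$, which proves (iii).

For (i), it suffices to show that the difference tends to $0$ along a subsequence of any sequence $(n_k,t_k)$ as above. Part (ii), applied to $Q^{v'}$, gives $Q^{v'}_{n_k}(t_k)\to0$ for $v'\ne v$. Applied to $R$, it gives $R_{n_k}(t_k)\to0$ if $v\notin\mathcal V$. In view of \eqref{eq:tail}, it remains to compare $R$ with $Q^v$ for $v\in\mathcal V$.

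By Proposition \ref{prop:split}, $\Phi(n_k,t_k)\to\Theta_1D_v$, where $\Theta_1=\Phi_0[P]\diag(h_-,h_+)$. We may assume that $\Theta(n_k,t_k)\to\Theta_2$. Both $\Theta_1$ and $\Theta_2$ have Schur columns and determinant $a_v$, so they are inner. By Proposition \ref{prop:Q}, $a_{<v}a_{>v}\Theta_1\Theta_2^{-1}$ is bounded. Thus $a_v$ divides $a_{<v}a_{>v}\Theta_1\adj\Theta_2$, and hence divides $\Theta_1\adj\Theta_2$. So $\Theta_1\Theta_2^{-1}$ is inner with determinant $1$. Its value at $0$ is then unitary and upper triangular with positive diagonal, so $\Theta_1(0)=\Theta_2(0)$. By \eqref{eq:zero}, $R_{n_k}(t_k)-Q^v_{n_k}(t_k)\to0$.
\end{proof}

\section{The region $|n|<2t$}\label{sec:rad}

Put
\[
F_j(v,t)=\frac12\sum_{|n-vt|<\sqrt t}R_n(t)e^{-itp_j(n/t)},\qquad
\mathcal N(v,t)=\sqrt t\sum_{|n-vt|\le2\sqrt t}|R_n(t)|^2 .
\]
Call $v\in(-2,2)$ \emph{regular} if, at both points $e^{i\xi_j(v)}$, the matrix $\Phi^0$ has an invertible nontangential limit with unit columns. Almost every $v$ is regular. In this section we fix a regular $v$ and an index $j$, which we drop. We write $\zeta=e^{i\xi}$ and $c=\cos\xi\neq0$. Note that $|a(\zeta)|=e^{-\pi|\beta|}$.

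\begin{prop}\label{prop:amp}
If $t_k\to\infty$ and $\mathcal N(v,t_k)$ is bounded, then $|F(v,t_k)|^2\to\nu(v)$.
\end{prop}

\begin{proof}
We pass freely to subsequences and write $t$ for $t_k$.

\emph{Step 1: rescaling.} For $|y|\le1$ and $w\in\mathbb C$ let $n=\lfloor vt+y\sqrt t\rfloor$, $\lambda=\zeta e^{iw/\sqrt t}$, $\epsilon_n=E(\zeta;n,t)$ and
\[
q_t(y)=\sqrt t\,R_n(t)\bar\epsilon_n,\qquad u_t(w,y)=\diag(1,\bar\epsilon_n)U(\lambda;n,t).
\]
Taylor expansion gives, locally uniformly,
\[
E/\epsilon_n\to e^{i\theta},\quad\theta=yw-cw^2,\qquad e^{itp(n/t)}/\epsilon_n\to e^{iy^2/4c}.
\]
We may assume that $q_t\to q$ weakly in $L^2(-1,1)$.

Apply Lemma \ref{lem:bdry} with $\delta$ a large multiple of $t^{-1/2}$. Since $a(\zeta)\ne0$, it shows that $u_t$ is bounded on bounded subsets of $\im w\ge0$. The relations $u_t(\bar w)^*=u_t(w)^{-1}$ and $\det u_t=E/\epsilon_n$ give the same in $\im w\le0$. Put $\Pi=\diag(0,1)$ and $\mathsf q=\left[\begin{smallmatrix}0&-\bar q\\q&0\end{smallmatrix}\right]$, and define $\mathsf q_t$ likewise. One step in $n$ multiplies $u_t$ on the left by
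\[
I+t^{-1/2}(iw\Pi+\mathsf q_t)+O(t^{-1}+|R_n|^2).
\]
The error terms sum to $O(t^{-1/2})$. By Cauchy--Schwarz, $u_t$ is asymptotically equicontinuous in $y$. So $u_t\to u$ locally uniformly, where $u$ is entire in $w$, unitary for real $w$, and
\begin{equation}\label{eq:ZS}
u_y=(iw\Pi+\mathsf q)u .
\end{equation}
By \eqref{eq:U}, for $\im w>0$ the matrix $\diag(1,\bar\epsilon_n)\Phi(n,t)\diag(1,\epsilon_n)$ tends to
\[
m(w,y)=u\,\Phi^0(\zeta)\diag(1,e^{-i\theta}).
\]
The columns of $m$ are bounded by $1$ there, and $\det m=a(\zeta)$. For $|y|<1$, \eqref{eq:off} with $N\approx\sqrt t$ shows that $m_{12}$ and $m_{21}$ are $O(Y^{-1/2})$ at $w=iY$ as $Y\to\infty$.

\emph{Step 2: the form of $q$.} The entire function
\[
A=u_wu^{-1}=m_wm^{-1}+i(y-2cw)\,m\Pi m^{-1}
\]
is skew-Hermitian for real $w$. By Cauchy's estimate and reflection,
\[
\|A\|\le C(1+|w|+|\im w|^{-1}).
\]
The sub-mean value inequality for $\log\|A\|$ on unit disks removes the last term. So $A$ has degree at most $1$ in $w$. On the imaginary axis $m\Pi m^{-1}\to\Pi$. Hence $A=i(y-2cw)\Pi+B(y)$, and on that axis
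\[
m\Pi m^{-1}=\Pi+\frac{B}{i(y-2cw)}+O(|w|^{-2}).
\]
The left side is idempotent, so $\Pi B+B\Pi=B$, which means that $B$ is off-diagonal. By \eqref{eq:ZS}, $A_y=i\Pi+[iw\Pi+\mathsf q,A]$. The coefficient of $w$ gives $B=-2c\,\mathsf q$, and the constant term gives $2cq'=iyq$. Thus
\[
q=q_0e^{iy^2/4c},\qquad F(v,t)\to q_0 .
\]

\emph{Step 3: the modulus of $q_0$.} Set $y=0$ and $b=2c|q_0|^2$. The equation $u_w=Au$ gives
\[
m_{11}'=2c\bar q_0m_{21},\qquad m_{21}'=-2icw\,m_{21}-2cq_0m_{11}.
\]
In closed subsectors of $0<\arg w<\pi$ we have $m_{21}'=O(|w|^{-1})$. Therefore
\[
m_{21}=iq_0m_{11}/w+O(|w|^{-2}),\qquad m_{11}'=ib\,m_{11}/w+O(|w|^{-2}).
\]
The second column is treated in the same way. So, in such subsectors,
\begin{equation}\label{eq:k}
m\diag(w^{-ib},w^{ib})\to\diag(k_1,k_2)\quad(w\to\infty),\qquad k_1k_2=a(\zeta).
\end{equation}

Suppose $c>0$, and write $|a|$ for $|a(\zeta)|$. In the second quadrant $|e^{i\theta}|\le1$, so $\|u\|\le2/|a|$ by \eqref{eq:aU}. Since $\|u\|=1$ on the negative axis, the Phragm\'en--Lindel\"of principle gives $\|u\|\le(2/|a|)^{2-2\vartheta/\pi}$, where $\vartheta=\arg w$. By \eqref{eq:key}, $|m_{11}|\le|a|\|u\|+|e^{i\theta}|$, and also $|m_{22}|\le1$. Letting $|w|\to\infty$ and then $\vartheta\to\pi$, we get
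\[
|k_1|e^{-\pi b}\le|a|,\qquad|k_2|e^{\pi b}\le1 .
\]
Both are equalities, because $|k_1k_2|=|a|$. In the first quadrant, the same argument for $ue^{-i\theta}$ gives $|k_2|=|a|$ and $|k_1|=1$. Hence $|a|=e^{-\pi b}$. If $c<0$, the quadrants exchange roles and $|a|=e^{\pi b}$. In both cases $b=\beta$, that is, $|q_0|^2=\nu$.
\end{proof}

\begin{prop}\label{prop:phase}
Assume in addition that $a_v=1$ and that $\sum|n|^\alpha|R_n(0)|<\infty$ for some $0<\alpha<1$. Then $F(v,t_k)t_k^{-i\beta}$ has a limit that does not depend on the sequence $t_k$.
\end{prop}

\begin{proof}
We first show that $q_0k_1/k_2$ does not depend on the sequence. Let $u,\hat u$ be two limits, taken at $y=0$. The matrix $\hat uu^{-1}=\hat mm^{-1}$ is entire, bounded in the upper half-plane and unitary on $\mathbb R$. It is therefore constant, and by \eqref{eq:k} it equals $\diag(\hat k_1/k_1,\hat k_2/k_2)$. This matrix conjugates $A$ into $\hat A$, so $\hat q_0\hat k_1/\hat k_2=q_0k_1/k_2$. Since $k_1k_2=a(\zeta)$, it now suffices to show that $k_1$ is a fixed constant times $\lim t_k^{-i\beta/2}$, along subsequences on which this limit exists.

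We have
\begin{equation}\label{eq:prod}
\psi^0=\Bigl(\prod_{n\ge0}\diag(\lambda^n,1)K_n^{-1}\diag(\lambda^{-n},1)\Bigr)e_2,
\end{equation}
and there is a similar formula for $\phi^0$. The products converge in the Banach algebra of absolutely convergent Fourier series with weight $(1+|l|)^\alpha$. So $\Phi^0$ is $\alpha$-H\"older on $\overline\D$.

Write $\lambda=\zeta e^{i\tau}$. Fix a small $\delta$ such that $|a|$ is bounded below for $|\tau|\le\delta$, $\im\tau\ge0$. Then $|a_{<v}|$ and $|a_{>v}|$ are bounded below there too. Near $\zeta$, the measure of $a_{<v}$ is carried by an arc ending at $\zeta$, with a H\"older density equal to $2\pi|\beta|$ at the endpoint. Subtracting this value in the canonical factorization and integrating the constant explicitly, we find
\begin{equation}\label{eq:endpoint}
a_{<v}(\zeta e^{-d})=(k_0+o(1))\,d^{\,i\beta}\quad(d\downarrow0),\qquad k_0\ne0 .
\end{equation}

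Let $h=t^{-1/2}$, $n=\lfloor vt\rfloor$ and $X(\tau)=\Phi(n,t)D_v^{-1}$. This matrix is uniformly bounded on the half-disk, and $\det X=1$. We claim that its columns satisfy
\begin{equation}\label{eq:line}
\log|Xe_l|\le C\bigl((h/|x|)^{1/2}+h^\alpha\bigr)\qquad\text{at }\tau=x+ih,\ |x|\le\delta/2 .
\end{equation}
We may assume $|x|\ge4h$ and, by symmetry, $l=1$.

If $cx>0$, we use $|\phi|\le1$. The bounded harmonic function $\log|a_{<v}|$ vanishes on this half of the diameter, so it is $O(h/|x|)$ at $\tau$.

If $cx<0$, then $\tw-v\le-|cx|/2$ on the half-disk with center $x$ and radius $|x|/2$. By \eqref{eq:modE}, $|E|\le e$ on this half-disk, and $|E|\le e^{1-|cx|/(2h)}$ at $\tau$. Lemma \ref{lem:bdry} gives $\log\|U\|\le Ch/|x|$ at $\tau$. Also $|\psi^0|\ge1-Ch^\alpha$ and $|a|\le|a_{<v}|$. So \eqref{eq:line} follows from \eqref{eq:key}.

Now let $4h\le d\le\delta/8$. Majorize $\log|Xe_l|$ by the Poisson integral of \eqref{eq:line}, and note that the curved boundary contributes $O(d)$. On $|\tau-id|\le d/2$ we obtain, for the Hilbert--Schmidt norm,
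\[
2\le\|X\|_{HS}^2\le2+C\bigl((h/d)^{1/2}+h^\alpha+d\bigr).
\]
The lower bound comes from $\det X=1$. Parseval's identity on the circle $|\tau-id|=d/2$ then gives
\[
\|X'(id)\|\le Cd^{-1}\bigl((h/d)^{1/4}+h^{\alpha/2}+d^{1/2}\bigr).
\]
Integrate from $d=Yh$ to a fixed $d_0$, where $X(id_0)\to I$ by Proposition \ref{prop:split}. Letting $t\to\infty$ and then $d_0\to0$, we get $\limsup\|X(iYh)-I\|\le CY^{-1/4}$. With \eqref{eq:endpoint}, this yields
\[
m_{11}(iY,0)=k_0Y^{i\beta}\bigl(1+O(Y^{-1/4})\bigr)\lim t_k^{-i\beta/2}.
\]
Comparison with \eqref{eq:k} gives $k_1=k_0e^{\pi\beta/2}\lim t_k^{-i\beta/2}$.
\end{proof}

\section{Estimates in $\ell^2$}\label{sec:est}

Let $\Lambda_\varepsilon(t)=\{n:|R_n(t)|>\varepsilon\}$. This set has at most $C\varepsilon^{-2}$ elements. Put
\[
M_\varepsilon(t)=\sum_{n\in\Lambda_\varepsilon(t)}\log(1+|R_n(t)|^2).
\]

\begin{lem}\label{lem:large}
We have $\limsup_{t\to\infty}M_\varepsilon(t)\le M_d$ for $0<\varepsilon<1$, and
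\[
\lim_{\varepsilon\to0}\liminf_{t\to\infty}M_\varepsilon(t)=M_d .
\]
\end{lem}

\begin{proof}
Fix $\varepsilon$ and $t_k\to\infty$. Along a subsequence, $\Lambda_\varepsilon(t_k)$ stays within a bounded distance of points $n_k^1,\dots,n_k^N$ whose mutual distances tend to infinity, and $R_{n_k^i+n}(t_k)\to P^i_n$ for each $n$. By Theorem \ref{thm:sup}(ii), each $a[P^i]$ is a Blaschke product. Let $L_k\to\infty$ so slowly that the intervals $|n-n_k^i|\le2L_k$ are disjoint and the convergence to $P^i$ holds in $\ell^2$ on them.

Cut $R(t_k)$ at the points $n_k^i\pm L_k$. For a cut of any sequence $R$ at $n$, we have
\[
a[R]=a[R1_{<n}]\,a[R1_{\ge n}]-\phi_{n,2}\psi_{n,1}.
\]
At our cuts the last term tends to $0$, by \eqref{eq:off}. The coefficients $a$ of the $N$ central pieces tend to $a[P^i]$, by Proposition \ref{prop:jost}(iv). The other pieces are bounded by $\varepsilon$. By Lemma \ref{lem:small} and Hurwitz's theorem, $a=g\prod_ia[P^i]$, where $g$ is Schur and has no zero in $|\lambda|<r_\varepsilon$. Hence
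\[
\mu(\{|\lambda|<r_\varepsilon\})\le\sum_iM(P^i)\le M_d .
\]
Along the subsequence, $\limsup M_\varepsilon(t_k)\le\sum_iM(P^i)$, which gives the first claim. For any $\varepsilon_k\to0$ we also have $\liminf M_{\varepsilon_k}(t_k)\ge\sum_iM(P^i)$. Since $r_\varepsilon\to1$ as $\varepsilon\to0$, the second claim follows.
\end{proof}

\begin{lem}\label{lem:W}
For any choice of phases, $W$ is dispersed, $\|W(t)\|_\infty\to0$ and $\limsup\|W(t)\|_2^2\le M_{ac}$. For a suitable choice, $\langle R(t),W(t)\rangle\to M_{ac}$. Under the hypothesis of Theorem \ref{thm:l2}\textup{(ii)}, this choice can be taken in the form stated there.
\end{lem}

\begin{proof}
Let $W^1,W^2$ be the two terms of \eqref{eq:W}. For any $f_j\in L^2$, Cauchy--Schwarz gives
\[
\|W^j\|_\infty\le t^{-1/4}\|f_j\|_{L^2},\qquad\|W^j\|_2^2\le(1+t^{-1/2})\|f_j\|_{L^2}^2 .
\]
So, up to a small error in $\ell^2$, we may restrict $f_j$ to the set where $|v|\le2-1/L$ and $\nu_j\le L$. Then $W^j=O(t^{-1/2})$, so $W$ is dispersed. Moreover the amplitude $W_n^je^{-itp_j(n/t)}$ has increments $O(t^{-1})$ in $n$. The derivative $(p_1-p_2)'=\xi_1-\xi_2$ is monotone and stays in a compact subset of $(-2\pi,0)$. Thus the partial sums of $e^{it(p_1-p_2)(n/t)}$ are bounded, and summation by parts gives $\langle W^1,W^2\rangle=O(t^{-1/2})$. This proves the first sentence.

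Next,
\[
\langle R,W\rangle=\sum_j\int F_j\bar f_j\,dv,\qquad|F_j|^2\le\mathcal N\ \ (t\ge1),\qquad\int\mathcal N\,dv=4\|R\|_2^2 .
\]
By Proposition \ref{prop:amp}, $(|F_j|-\sqrt{\nu_j})1_{\{\mathcal N\le L\}}\to0$ a.e.\ on $(-2,2)$ for each $L$. The set $\{\mathcal N>L\}$ has measure at most $C/L$. So $|F_j|\to\sqrt{\nu_j}$ in measure on $(-2,2)$. Being bounded in $L^2$, it also converges weakly in $L^2$. Choosing $f_j=\sqrt{\nu_j}\,e^{i\arg F_j}$, we get $\langle R,W\rangle\to M_{ac}$.

Under the decay hypothesis, let $C_j(v)$ be the limit in Proposition \ref{prop:phase}. It is defined a.e., because $\liminf_t\mathcal N(v,t)<\infty$ a.e.\ by Fatou's lemma, and $|C_j|^2=\nu_j$. As before, $F_jt^{-i\beta_j}\to C_j$ in measure and weakly in $L^2$. So $f_j=C_jt^{i\beta_j}$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:l2}]
We begin with (iii). Given $\eta>0$, replace $X$ and $X'$ by their approximants, with a common constant $L$. This costs $2\eta$ in norm. The image under $\tw$ of the discrete and singular parts of $\mu$ is singular with respect to Lebesgue measure. So for any $\eta'>0$ there is a finite union $O$ of open intervals, of total length at most $\eta'$, with $\mu(\{\tw\in O\})\ge M_d+M_s-\eta'$.

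Let $\Gamma$ be the set of $n$ with $n/t\in O$ that lie neither in $\Lambda_\varepsilon(t)$ nor in the support of $X(t)$. By Theorem \ref{thm:sup}(iii) and Lemma \ref{lem:large},
\[
\sum_{n\in\Gamma}|R_n|^2\ge M_s-\eta'-L\varepsilon^2-o(1),\qquad\sum_{n\in\Gamma}|X'_n|^2\le L^2\eta'+o(1).
\]
Letting $\varepsilon,\eta'\to0$ and then $\eta\to0$ proves (iii).

Now take $W$ from Lemma \ref{lem:W}. Since $\Lambda_\varepsilon$ has boundedly many elements and $\|W\|_\infty\to0$,
\[
\sum_{n\notin\Lambda_\varepsilon}|R_n-W_n|^2\le(1+\varepsilon^2)(M-M_\varepsilon(t))-2\re\langle R,W\rangle+\|W\|_2^2+o(1).
\]
By the two lemmas, the left side of \eqref{eq:defect} is at most $M-M_d-M_{ac}=M_s$. The reverse inequality is (iii) with $X=(R-W)1_{\Lambda_\varepsilon}$ and $X'=W$.

Finally assume $M_s=0$. Put $S^J=\sum_{i\le J}Q^{v_i}$, and let $\tau_J$ be the corresponding tail of \eqref{eq:tail}. Theorem \ref{thm:sup}(iii), applied to each $Q^{v_i}$, shows that these solutions separate in $\ell^2$. Hence
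\[
M(S^J(t))\to\sum_{i\le J}M(Q^{v_i})\le M_d .
\]
By Theorem \ref{thm:sup}(i), the $\ell^2$ norm of $R-S^J$ on $\Lambda_\varepsilon$ is at most $C\tau_J/\varepsilon+o(1)$. So the mass of $S^J$ outside $\Lambda_\varepsilon$ is at most
\[
M_d-M_\varepsilon(t)+C\tau_J/\varepsilon+o(1),
\]
and this controls the squared $\ell^2$ norm of $S^J$ there. The norm of $W$ on $\Lambda_\varepsilon$ tends to $0$, and $R-W$ is controlled outside $\Lambda_\varepsilon$ by \eqref{eq:defect}. Letting $t\to\infty$, then $J\to\infty$, then $\varepsilon\to0$, and using Lemma \ref{lem:large}, we obtain \eqref{eq:res}. This proves (i) and (ii).
\end{proof}

\section*{Appendix: Genericity and a counter-example}

\begin{prop}\label{prop:generic}
The data with $M_s=0$ form a dense $G_\delta$ subset of $\ell^2$. This set contains all exponentially decaying data, and all data in $\ell^1$ without spectral singularities.
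\end{prop}

\begin{proof}
For exponentially decaying data, \eqref{eq:prod} converges in an annulus around $\T$, so $a$ extends holomorphically across $\T$. For data in $\ell^1$ it converges uniformly on $\T$, so $a$ is continuous on $\overline\D$, and then it vanishes on the support of its singular measure. This gives the second sentence, and with it density.

By Proposition \ref{prop:jost}(iv), $R\mapsto a$ is continuous from $\ell^2$ to $H^1$. So $M_d$ is lower semicontinuous by Hurwitz's theorem, and $M_{ac}$ by Fatou's lemma. Thus $M_s=M-M_d-M_{ac}$ is upper semicontinuous, and its zero set is a $G_\delta$.
\end{proof}

\begin{prop}
For every $\sigma>0$ there is an initial value with no eigenvalue, decreasing faster than any power of $|n|$, such that $M_s=\sigma$ and $M=\sigma+2+\log4$. The solution tends to $0$ in $\ell^\infty$, but it is not the sum of a concentrated and a dispersed family.
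\end{prop}

\begin{proof}
Put
\[
a(\lambda)=\frac12\exp\Bigl(-\frac\sigma2\,\frac{1+\lambda}{1-\lambda}-(1-\lambda)^{-1/2}\Bigr).
\]
This function is smooth on $\overline\D$, bounded by $1/2$ and has no zero in $\D$. Since $(1-\lambda)^{-1/2}\in H^1$, the singular part of $\mu_a$ is $\sigma\delta_1$. Let $b$ be an outer function with $|b|^2=1-|a|^2$ on $\T$. Both $b$ and $1/b$ are smooth on $\overline\D$. The vectors $e_1$ and $(b,a)^T$ are primitive. By Proposition \ref{prop:jost}(iii) and its proof, they are the columns of $\Phi_0[R]$ for some $R\in\ell^2$ supported in $n\ge0$. Then $a[R]=a$, which gives the values of $M_s$ and $M$.

We prove that $R$ decreases rapidly. Write $(x,y)^\perp=(\bar y,-\bar x)$. On $\T$ we have
\[
e_2=\bar a\psi_0-b\psi_0^\perp,\qquad T_n\psi_n=\lambda\psi_{n+1},\qquad T_n\psi_n^\perp=\psi_{n+1}^\perp .
\]
So the second component of $T_{n-1}\cdots T_0e_2$ is $\bar a\lambda^n\psi_{n,2}+b\,\overline{\psi_{n,1}}$. For $n\ge1$ it is a polynomial vanishing at $0$. Dividing by $b$ and integrating over $\T$, we get
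\[
\overline{\psi_{n,1}(0)}=-\frac1{2\pi}\int_0^{2\pi}\frac{\bar a}{b}\,e^{in\xi}\psi_{n,2}\,d\xi .
\]
By \eqref{eq:zero}, the left side has modulus at least $a(0)|R_n|$. The right side is bounded by the $\ell^2$ norm of the Fourier coefficients of $\bar a/b$ with index at most $-n$. This norm decreases rapidly, because $\bar a/b$ is smooth.

The last sentence of the proposition follows from Theorems \ref{thm:sup}(i) and \ref{thm:l2}(iii).
\end{proof}

\end{document}
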